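\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fq}{\mathfrak q}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fv}{\mathfrak v}
\newcommand{\fy}{\mathfrak y}
\newcommand{\fz}{\mathfrak z}
\DeclareMathOperator{\Ad}{Ad}
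\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Dimension for Analytic Expanding Maps of Tori]{Dimension of Invariant Measures and Invariant Sets for Analytic Expanding Maps of Tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a real analytic expanding map of a torus of arbitrary dimension, with totally irreducible action on homology. We prove that the dimension of every ergodic measure equals its Lyapunov dimension. Hence the Hausdorff and box dimensions of every compact invariant set equal the zero of the sub-additive topological pressure, every such set carries an ergodic measure of full dimension, and the dimension of repellers varies continuously with the map. No genericity, transversality, domination or bunching is assumed. We realize the Oseledets splitting as a random point of a nilpotent group and show that a loss of dimension forces super-exponentially close overlaps in a quotient of this group. These overlaps are then excluded by an analytic and arithmetic argument.
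\end{abstract}

\maketitle

\section{Introduction}

A basic task of the dimension theory of dynamical systems is to compute the dimension of an invariant set or measure from entropy and rates of expansion (see the book \cite{Pe}). For conformal expanding maps this was done by Bowen \cite{Bo} and Ruelle \cite{Ru}. The Hausdorff dimension of a repeller $\Lambda$ is the root $s$ of
\[
P(f|_\Lambda,-s\log\|Df\|)=0 .
\]
The box dimension has the same value, some ergodic measure has dimension $s$, and $s$ depends continuously on $f$.

Without conformality each of these statements can fail. The carpets of Bedford \cite{Be} and McMullen \cite{Mc} have different Hausdorff and box dimensions. The dimension may jump under perturbation \cite{PW}, and it may exceed the supremum of the dimensions of invariant measures \cite{DS}. Gatzouras and Peres \cite{GP} asked for which expanding maps every compact invariant set carries an ergodic measure of full dimension. Kenyon and Peres \cite{KP} had proved this for direct sums of conformal toral endomorphisms.

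The expected value of the dimension is the zero of the sub-additive pressure of the singular valued potentials, which goes back to Falconer \cite{Fa88,Fa94}. It is always an upper bound, for the Hausdorff dimension by \cite{Zh,BCH} and for the box dimension by Feng and Simon \cite{FS1}. Cao, Pesin and Zhao \cite{CPZ} proved that it varies continuously with the map. They also gave a lower bound by the zero of a super-additive pressure, which is in general smaller.

Equality is known in several situations. For self-affine sets with a separation condition and sufficiently irreducible linear parts, it was proved in the plane by B\'ar\'any, Hochman and Rapaport \cite{BHR,HR}, and recently in all dimensions by Li, Pan and Zhang \cite{LPZ}. Rapaport \cite{Ra} treated diagonal systems under exponential separation. For non-linear systems there are results for almost every parameter in transversal families \cite{FS2} and the dichotomy of Ren and Shen \cite{RS} for Weierstrass-type graphs. The closest work is that of Li, Pan, Tong and Xu \cite{LPTX}. Using ideas of Wu \cite{Wu}, they prove equality for generic surface repellers, and for surface repellers with a non-integrable dominated splitting. The non-perturbative results in this list come from dimension formulas for Bernoulli measures. Arbitrary ergodic measures were treated by Jordan and Rapaport \cite{JR} for exponentially separated self-similar systems on the line.

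Our aim is a formula for non-linear maps, in every dimension, that has no exceptions. We show that for analytic expanding maps of tori a condition on the homotopy class is enough. If the action on homology is totally irreducible, then \emph{every} ergodic measure of \emph{every} analytic expanding map in the class has dimension equal to its Lyapunov dimension (Theorem \ref{measures}). It follows that all four statements of the conformal theory hold for these maps, the first three for all compact invariant sets (Theorems \ref{sets} and \ref{continuity}). The Lyapunov spectrum may have multiplicities, the measure need not have product structure, and the fast foliations may or may not depend on the past.

The proof studies the cocycle of composition operators on analytic functions. Its Oseledets splitting is a random point $\Xi$ of a graded nilpotent group $U$, and projecting along a fast foliation amounts to observing a coset of $\Xi$. If the dimension formula fails, some quotient $U/V$ carries too little entropy, and we take one with the least entropy. Minimality forces $V$ to be normal. It also forces entropy to grow under convolution in $U/V$, and this produces super-exponentially close overlaps. Finally, overlaps give approximate periods of an analytic set in the universal cover. Total irreducibility makes these periods span a lattice, and this leads to a contradiction.

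Several ingredients are borrowed. The passage from entropy growth to overlaps follows the scheme of Hochman \cite{Ho}, with the inequality of Kaimanovich and Vershik \cite{KV}. Repeated convolutions are used as in \cite{LMP,Ho,Ra}. Normality of $V$ plays the role of the alignment of cylinders in \cite{HR}. We use Furstenberg's chains of conditional measures \cite{Fu}, local entropy averages \cite{HS}, and a form of Ledrappier's invariance principle \cite{Le}. Our spaces of functions are a version of non-stationary normal forms \cite{GK,KS}.

Section \ref{prelim} fixes notation and Section \ref{results} states the results. In Section \ref{group} we construct the group $U$ and state the main technical theorem. Section \ref{minimal} derives overlaps from its failure, and Section \ref{periods} excludes them. Section \ref{proofs} deduces the main results, and Section \ref{application} treats continuity of dimension.

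\section{Notations and Preliminaries}\label{prelim}

\subsection{Expanding maps of tori}
Let $f$ be a real analytic map of $\T^d=\R^d/\Z^d$ which is expanding for some Riemannian metric. A lift $\tilde f$ is a diffeomorphism of $\R^d$ with $\tilde f(y+k)=\tilde f(y)+Ak$ for $k\in\Z^d$, where $A$ is an integer matrix. We call $f$ \emph{totally irreducible} if no power $A^q$, $q\ge1$, preserves a rational subspace other than $0$ and $\R^d$. This depends only on the homotopy class of $f$. For example, $A$ may be the companion matrix of any algebraic integer of degree $d$ whose conjugates are all real and greater than one.

\subsection{Lyapunov dimension and sub-additive pressure}
Let $\mu$ be an ergodic measure with entropy $h=h_\mu(f)$, Lyapunov exponents $0<\lambda_1<\lambda_2<\dots<\lambda_{\max}$ and multiplicities $d_1,d_2,\dots$. For $s\in[0,d]$ let $\varphi^s(\mu)$ be the sum of the $[s]$ smallest exponents, counted with multiplicity, plus $s-[s]$ times the next one. The \emph{Lyapunov dimension} $\dim_L\mu$ is the solution $s$ of $\varphi^s(\mu)=h$.

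Let $\Lambda$ be a non-empty compact set with $f(\Lambda)\subset\Lambda$. By the variational principle \cite{CFH}, the sub-additive pressure of the singular valued potentials on $\Lambda$ is
\[
P_{\rm sub}(\Lambda,s)=\max\{h_\mu(f)-\varphi^s(\mu):\ \mu\text{ ergodic},\ \mu(\Lambda)=1\}.
\]
The maximum exists by upper semi-continuity. So the zero $s(\Lambda)$ of the pressure satisfies
\begin{equation}\label{smax}
s(\Lambda)=\max\{\dim_L\mu:\ \mu\text{ ergodic},\ \mu(\Lambda)=1\}.
\end{equation}

\subsection{Coding}\label{coding}
Replacing $f$ by an iterate and $\mu$ by an ergodic component changes none of the dimensions we study. We therefore assume $\|D\tilde f^{-1}\|\le1/4$. Choose a translate $\mathbb I$ of $[0,1)^d$ such that the $\mu$-measures of the $2^{-n}$-neighborhoods of $\partial\mathbb I$ are summable. Almost every translate will do.

An orbit $(x_n)$, lifted to $\mathbb I$, has \emph{digits} $a_n=\tilde f(x_n)-x_{n+1}$ in a finite set $\mathcal A\subset\Z^d$. Thus $x_n=g_{a_n}(x_{n+1})$, where $g_a(y)=\tilde f^{-1}(y+a)$. The digits identify the natural extension of $(f,\mu)$ with an ergodic shift $(\Omega,\sigma,\mathbb P)$, $\Omega=\mathcal A^\Z$. We call $w=(a_n)_{n<0}$ the \emph{past}. We identify $x=x_0$ with the \emph{future} $(a_n)_{n\ge0}$. For $r<n$,
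\begin{equation}\label{vector}
g_{a_r}\circ\dots\circ g_{a_{n-1}}(y)=\tilde f^{-(n-r)}(y+k),\qquad k=\sum_{r\le j<n}A^{n-1-j}a_j .
\end{equation}
We call $k$ the \emph{vector} of the word $a_{[r,n)}$. The word is determined by $k$ and $x_n$.

Fix a ball $\mathbb B\supset\mathbb I$ which all $g_a$ map into its interior. Fix also a convex complex neighborhood $\mathbb D$ of $\overline{\mathbb B}$ on which the $g_a$ are holomorphic $\frac13$-contractions into a compact subset of $\mathbb D$.

\subsection{The Ledrappier--Young formula}
The $i$-th \emph{fast leaf} of $\omega\in\Omega$ consists of the points $y$ with
\[
\limsup_{n\to\infty}\tfrac1n\log|g_{a_{-n}}\circ\dots\circ g_{a_{-1}}(y)-x_{-n}|<-\lambda_i .
\]
The entropy along these leaves is the exponential rate of decay of the conditional measures of small Bowen balls, for any measurable partition subordinate to the leaves. We use the theorem of Ledrappier and Young \cite{LY} in the form given for endomorphisms by Qian and Xie \cite{QX}.

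\begin{proposition}\label{LY}
There are $\gamma_j\in[0,d_j]$ such that $h=\sum_j\gamma_j\lambda_j$, the entropy along the $i$-th fast leaves is $\sum_{j>i}\gamma_j\lambda_j$, and the pointwise dimension of $\mu$ exists and equals $\sum_j\gamma_j$ almost everywhere.
\end{proposition}

\subsection{Conventions}
We write $H$ for Shannon entropy and $I$ for mutual information. A list of random variables also stands for the $\sigma$-algebra it generates. Constants $c,C>0$ may change from line to line. Asymptotic estimates of random quantities hold in probability, and \emph{tight} means bounded in probability. We use the following standard facts.
\begin{enumerate}
\item[(C1)] Limits of random objects are subsequential limits of joint laws. By Lusin's theorem, measurable functions of a coordinate with a fixed law pass to the limit as if they were continuous. If $(\alpha_n,\beta_n)\to(\alpha,\beta)$ and the $\alpha_n$ lie in a fixed finite set, then $\limsup H(\alpha_n|\beta_n)\le H(\alpha|\beta)$.
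\item[(C2)] Let $\alpha$ take at most $e^{Cn}$ values. We write $\alpha\prec\beta$ if, with probability tending to one, $\beta$ confines $\alpha$ to $e^{o(n)}$ values. We write $\alpha\asymp\beta$ if also $\beta\prec\alpha$. By Fano's inequality, $\alpha\prec\beta$ implies $H(\alpha|\beta)=o(n)$. This remains true if $C$ is random and uniformly integrable.
\item[(C3)] An equivariant subspace of a linear cocycle over an invertible ergodic system is the sum of its intersections with the Oseledets spaces.
\end{enumerate}
We use stratification, definable choice and the monotonicity theorem for semialgebraic sets, with bounds that depend only on the complexity \cite{vdD}. For semianalytic sets we use stratification and the \L ojasiewicz inequality \cite{BM}.

\section{Main Results: dimension of measures and of invariant sets}\label{results}

In this section $f$ is a totally irreducible real analytic expanding map of $\T^d$, $d\ge1$.

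\begin{theorem}\label{measures}
For every ergodic $f$-invariant probability measure $\mu$,
\[
\lim_{r\to0}\frac{\log\mu(B(x,r))}{\log r}=\dim_L\mu\qquad\text{for $\mu$-almost every }x .
\]
In particular, $\dim_H\mu=\dim_L\mu$.
\end{theorem}

\begin{theorem}\label{sets}
For every non-empty compact set $\Lambda$ with $f(\Lambda)\subset\Lambda$,
\[
\dim_H\Lambda=\underline{\dim}_B\Lambda=\overline{\dim}_B\Lambda=s(\Lambda),
\]
where $s(\Lambda)$ is the root of $P_{\rm sub}(\Lambda,s)=0$. Moreover, $\Lambda$ carries an ergodic measure of dimension $\dim_H\Lambda$.
\end{theorem}

\begin{remark}
The carpets of \cite{Be,Mc} show that both theorems fail for the linear map $A=\mathrm{diag}(2,3)$. Analyticity is essential to the argument of Section \ref{periods}. We make no claim about maps that are only smooth, or about repellers in other manifolds.
\end{remark}

\section{The Oseledets splitting as a point of a nilpotent group}\label{group}

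We fix an ergodic measure $\mu$ with $h>0$ and a number $\lambda^*\ge\lambda_{\max}$.

\subsection{The cocycle of composition operators}\label{cocycle}
Let $\mathcal H$ be the real Hilbert space of square integrable holomorphic functions on $\mathbb D$ that are real at real points. The operators $\phi\mapsto\phi\circ g_{a_0}$ are compact and injective. The multiplicative ergodic theorem \cite{Ma,LL} gives an equivariant splitting with tempered projections,
\[
\mathcal H=\bigoplus_{\lambda\le\lambda^*}E_\lambda(\omega)\oplus E_>(\omega).
\]
The sum is finite, $E_\lambda$ is finite dimensional with exponent $-\lambda$ in both time directions, and the cocycle on $E_>$ has exponent less than $-\lambda^*$. The space $E_0$ consists of the constants. All other summands consist of functions vanishing at $x$.

The \emph{fast space} $F_\lambda=\bigoplus_{\lambda'\le\lambda}E_{\lambda'}$ is the set of those $\phi$ which can be written as
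\begin{equation}\label{fast}
\phi=\phi_n\circ g_{a_{-n}}\circ\dots\circ g_{a_{-1}},\qquad\limsup_{n\to\infty}\tfrac1n\log\|\phi_n\|\le\lambda .
\end{equation}
So $F_\lambda$ depends only on $w$, and its elements extend analytically to $\R^d$. Also $F_\lambda F_{\lambda'}\subset F_{\lambda+\lambda'}$, where \eqref{fast} defines $F_\lambda$ for all $\lambda$. Put $F=F_{\lambda^*}$.

Functions vanishing at $x$ to a high enough order lie in $E_>$. Let $\mathcal J$ be the space of jets of that order, identified at all points with a fixed space of polynomials. The \emph{slow space} $\bigoplus_{\lambda'>\lambda}E_{\lambda'}\oplus E_>$ is then the preimage of a subspace $S_\lambda(x)\subset\mathcal J$. This subspace belongs to the Oseledets filtration of the cocycle on jets and depends only on $x$.

Project a fixed generic sequence of vectors to the successive orthogonal complements in the flag $(F_\lambda)$, and orthonormalize. For almost every $w$ this identifies $F(w)$ with a fixed Euclidean space $\Gamma=\bigoplus\Gamma_\lambda$. The cocycle becomes a block upper triangular matrix $M=M(w,a_0)$, with block diagonal part $m$. We write $M_n,m_n$ for the products along an orbit. \emph{For all other objects, a subscript $n$ means composition with $\sigma^n$.} The norm of $M$ is bounded and the Birkhoff averages of $\log|\det M|$ have a finite limit. Hence $\log\|M^{-1}\|$ is integrable. The logarithms of the singular values of $m_n|\Gamma_\lambda$ are $-\lambda n+o(n)$, almost surely and in $L^1$.

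The same procedure gives bases in the successive quotients of the flag $(S_\lambda)$. These quotients are also isomorphic to the $E_\lambda$. So there is a block diagonal change of basis $b(\omega)$ such that $m^+=(b\circ\sigma)\,m\,b^{-1}$ depends only on $x$.

Let $\mathbf U$ be the group of block upper triangular matrices with identity diagonal blocks. Its Lie algebra is graded by positive \emph{weights} $\chi\in[\chi_{\min},\chi_{\max}]$, where the part of weight $\chi$ maps each $\Gamma_\lambda$ to $\Gamma_{\lambda-\chi}$. Let $\delta_t$ be the automorphism that multiplies this part by $e^{\chi t}$. The cocycle $\Ad m$ preserves this part and has the single exponent $\chi$ on it. There is a unique $\Xi(\omega)\in\mathbf U$ with $\Xi\Gamma_\lambda=E_\lambda$ for all $\lambda$. It satisfies
\begin{equation}\label{Xi}
\Xi\circ\sigma=M\,\Xi\,m^{-1},\qquad \phi(x)=e_0(\Xi^{-1}\phi)\quad(\phi\in F).
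\end{equation}
Here $e_0$ takes a constant function to its value and vanishes on $\Gamma_\lambda$ for $\lambda>0$.

We say that a random point is \emph{read from $B$ with accuracy $\rho$} if some function of $B$ lies within $\rho$ of it with probability tending to one. A semialgebraic or locally Lipschitz function of a variable with a fixed law is Lipschitz on compact sets of probability close to one. Applying such a function costs only a factor $e^{o(n)}$ in accuracy.

\begin{lemma}\label{read}
With accuracy $e^{-cn}$, the basis of $F(w)$ is read from $a_{[-n,0)}$, the point $x$ and the spaces $S_\lambda(x)$ from $a_{[0,n)}$, and $\Xi$ and $b$ from $a_{[-n,n)}$.
\end{lemma}
\begin{proof}[Proof of the lemma]
The product of the operators from time $-n$ to time $0$ depends only on $a_{[-n,0)}$. It maps the fast space onto $F_\lambda(w)$ with minimal norm at least $e^{-\lambda n-o(n)}$. On a complementary subspace its norm is at most $e^{-(\lambda+c)n}$. So $F_\lambda(w)$ is exponentially close to the span of its leading left singular vectors.

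Similarly, $S_\lambda(x)$ is exponentially close to a singular subspace of the cocycle on jets over the first $\varepsilon n$ steps. For small $\varepsilon$, that matrix is determined by $a_{[0,n)}$ up to an error $3^{-n}$. The remaining objects are locally Lipschitz functions of these.
\end{proof}

\subsection{Observations and their hulls}
An \emph{observation} is a $\sigma$-algebra $\cB$ on an invertible extension of $(\Omega,\sigma,\mathbb P)$ which contains $w$ and satisfies $\sigma^{-1}\cB=(\cB,a_0)$. Its \emph{information} is
\[
\theta(\cB)=I(a_0;\cB\,|\,w)=h-H(a_0|\cB).
\]
By the chain rule, $I(a_{[0,n)};\cB\,|\,w)=n\theta(\cB)$. Invariant sets of the system generated by $\cB$ are $\cB$-measurable. So $\theta(\cB)$ is the average of the informations of the ergodic components.

\begin{lemma}\label{track}
Let $(w,\zeta)$ be an observation, with $\zeta$ in a Polish space, and let $r$ be uniform in $[0,n)$. If $\zeta_r$ is read from $(r,w,a_{[0,r)},B)$ with accuracy $o(1)$, then $I(a_{[0,n)};B\,|\,w)\ge n\theta(w,\zeta)-o(n)$.
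\end{lemma}
\begin{proof}[Proof of the lemma]
By (C1), $\sum_{r<n}H(a_r|w,a_{[0,r)},B)\le nH(a_0|w,\zeta)+o(n)$.
\end{proof}

A connected subgroup $V=\exp\fv$ of $\mathbf U$ is \emph{graded} if it is $\delta_t$-invariant. A random graded subgroup is \emph{equivariant} if $V\circ\sigma=mVm^{-1}$. Then $V^+=bVb^{-1}$ is equivariant under $m^+$.

\begin{lemma}\label{neutral}
Let an ergodic extension of $\Omega$ be generated by an equivariant graded subgroup $V$. Then:
\begin{enumerate}
\item $H(a_0|w,V)=h=H(a_{-1}|x,V^+)$. In particular, $V$ is independent of the future given $w$, and $I(a_{[0,n)};w,V)$ and $I(a_{[-n,0)};x,V^+)$ are $o(n)$.
\item $H(\cP_0,\dots,\cP_{n-1}\,|\,a_{[0,n)})=o(n)$ for every finite partition $\cP$.
\end{enumerate}
\end{lemma}
\begin{proof}[Proof of the lemma]
For $r\le n$, the condition number of $\Ad m_r$ on each weight space is $e^{o(n)}$. Let $B$ be the cell of $V$ in a grid of mesh $e^{-\varepsilon n}$. Then $H(B)\le C\varepsilon n$, and $V_r$ is read from $(w,a_{[0,r)},B)$ with accuracy $o(1)$. Lemma \ref{track} gives $\theta(w,V)\le C\varepsilon$ for every $\varepsilon>0$. The second equality follows by reversing time.

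Likewise $(\omega,B)$ determines $\cP_r$ for most $r<n$. So the extension has zero relative entropy, and its entropy is $h$. This gives (2).
\end{proof}

We call a measure on a variety \emph{non-concentrated} if it vanishes on all proper real algebraic subvarieties.

\begin{lemma}\label{hull}
For every ergodic observation $\cB$ there is a $\cB$-measurable equivariant graded subgroup $V$, called the \emph{hull} of $\cB$, such that the law of $\Xi$ given $\cB$ is a non-concentrated measure on the coset $\Xi V$.
\end{lemma}
\begin{proof}[Proof of the lemma]
A probability measure on $\mathbf U$ is, in a unique way, a countable sum of non-concentrated measures on distinct irreducible varieties. The summands are mutually singular. Decompose the law of $\Xi$ given $\cB$ in this way, and let $Y$ be the variety of the summand to which $\Xi$ belongs. Conditioning on $a_0$ replaces the law by an absolutely continuous one. Hence $Y\circ\sigma=MYm^{-1}$.

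Let $p>0$ be the conditional probability, given $\cB$, of the value taken by $Y$. Then
\[
\log p\circ\sigma-\log p=\log\frac{\mathbb P(a_0|\cB,Y)}{\mathbb P(a_0|\cB)} .
\]
This is an integrable coboundary, so its mean $I(a_0;Y|\cB)$ is zero. By iteration, $Y$ is independent of the future given $\cB$. Since $Y$ is determined by $\cB$ and the future, it is $\cB$-measurable.

The variety $V=\Xi^{-1}Y$ is equivariant under conjugation by $m$. Applying (C3) to its ideal in each degree shows that $V$ is $\delta_t$-invariant. Thus $Y$ is invariant under the dilations $u\mapsto\xi\,\delta_t(\xi^{-1}u)$ for almost every $\xi\in Y$. By non-concentration this holds for every $\xi\in Y$. So for $\xi,u\in V$,
\[
\xi\,\delta_t(\xi^{-1})\,u=\xi\,\delta_t(\xi^{-1}\delta_{-t}u)\in V .
\]
Letting $t\to-\infty$ gives $\xi u\in V$. A Zariski closed subsemigroup of $\mathbf U$ is a connected subgroup. As $Y$ is a coset of $V$, it determines $V$.
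\end{proof}

Let $U=\exp\fu$ be the hull of the observation $w$. All other hulls are contained in $U$. For a graded subspace $\fv\subset\fu$ put
\[
J(\fv)=\sum_\chi\chi\,\dim(\fu_\chi/\fv_\chi).
\]
This is the exponent of volume growth on $\fu/\fv$. We also write $J(V)$ when $V=\exp\fv$. The following is our main technical result.

\begin{theorem}\label{tech}
Let $f$ be totally irreducible and $h>0$.
\begin{enumerate}
\item For almost every $w$, no non-zero $\phi\in F(w)$ vanishes almost everywhere for the law of $x$ given $w$.
\item Every ergodic observation $\cB$ with hull $V$ satisfies $\theta(\cB)\ge\min\{h,J(V)\}$.
\end{enumerate}
\end{theorem}

The proof occupies the next two sections.

\section{A minimal deficient factor and its overlaps}\label{minimal}

In this section we assume that Theorem \ref{tech}(2) fails. Irreducibility is not used here.

\subsection{Choosing the factor}
A \emph{factor} is an equivariant graded subgroup $V\subset U$ on the ergodic extension that it generates. It defines the observation $\cB_V=(w,V,\Xi V)$, whose information we denote by $\theta(V)$. Each coset $uV$ has a unique representative in $\exp(\fv^\perp)$, which is a polynomial of bounded degree in $u$ and is continuous in $V$. We use this representative as a coordinate.

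Call $V$ \emph{deficient} if $\theta(V)<J(V)$, and let $\theta$ be the infimum of $\theta(V)$ over deficient factors. If $\cB$ has hull $V'$, then $\cB_{V'}\subset\cB$. Hence $\theta<h$ by our assumption, and
\begin{equation}\label{min}
\theta(\cB)\ge\min\{\theta,J(V')\}\quad\text{for every ergodic observation $\cB$ with hull $V'$.}
\end{equation}

\begin{lemma}
There is a deficient factor $V$ with $\theta(V)=\theta>0$ which is the hull of $\cB_V$.
\end{lemma}
\begin{proof}[Proof of the lemma]
Take a minimizing sequence in which the dimensions of the weight spaces are constant, and pass to a limit of the laws of $(\omega,V)$. By (C1), some ergodic component of the limit has information at most $\theta$. It has the same value of $J$, so it is deficient. Replace it by the hull of its observation. This does not increase the information or decrease $J$, and the new factor is its own hull. If $\theta=0$, then $\cB_V$ is independent of the future given $w$. Then $V=U$ and $J(V)=0$, contrary to deficiency.
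\end{proof}

We fix this factor, regard $V$ as a part of $\omega$, and put $J=J(V)$ and $\cW=(w,V)$. Thus $0<\theta<\min\{h,J\}$.

\subsection{The factor is normal}

\begin{lemma}\label{curves}
Let $\nu\ne0$ be a non-concentrated measure on a coset of $V'=\exp\fv'$, and let $e\in\fv'$. Let $D_n\subset\mathbf U$ be semialgebraic sets of bounded complexity with $\dist(u,D_n)\to0$ for $\nu$-almost every $u$. Then, along a subsequence, there are semialgebraic curves of bounded complexity in $D_n$ which converge in $C^1$ to an arc $s\mapsto u\exp(se)$.
\end{lemma}
\begin{proof}[Proof of the lemma]
By Egorov's theorem, $\dist(u,D_n)\le\varepsilon_n\to0$ on a set of positive measure. Consider the set of all points of the coset within $\varepsilon_n$ of $D_n$. Its boundary lies in the zero set of a polynomial of bounded degree and unit norm. Along a subsequence these polynomials converge, and the limit is non-zero at some point $u$ of our set of positive measure. Hence a fixed ball around $u$ in the coset lies within $\varepsilon_n$ of $D_n$.

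Definable choice gives curves in $D_n$ that converge uniformly to $u\exp(se)$. Along a further subsequence, their coordinates are smooth and convex or concave on a common interval. On a smaller interval they converge in $C^1$.
\end{proof}

\begin{proposition}\label{normal}
The group $V$ is normal in $U$.
\end{proposition}
\begin{proof}
Suppose it is not. Let $\omega'$ be a copy of $\omega$, conditionally independent given $\cB_V$, and put $v=\Xi^{-1}\Xi'\in V$. By non-concentration, $\Ad v$ acts non-trivially on $\fu/\fv$ almost surely. Let $t\to\infty$, and let $r$ be uniform in $[0,C_0t)$, where $C_0>2\chi_{\max}/\chi_{\min}$ is an integer. All limits below are taken for the processes shifted by $r$, so they are stationary.

\emph{Step 1: counting volume.} Consider
\[
R_r=\Ad(m'_t)\Ad(v^{-1})\Ad(m_r)^{-1}:\ (\fu/\fv)_r\to(\fu/\fv)'_t .
\]
Let $\Pi_r$ be the product of its singular values that are at least $1$. Let $\ft_r\subset\fu_r$ be the preimage of the span of the other singular directions. Then $\log\Pi_0=tJ+o(t)$ and $\Pi_{C_0t}=1$.

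With probability close to one, $\|\Ad(m_\ell(\sigma^r\omega))^{-1}\|\le Ce^{-c\ell}$ for all $\ell$. A given singular value can lie in a fixed compact subinterval of $(0,\infty)$ at only boundedly many such times $r$. So for most $r$ every singular value is either very large or very small.

It follows that the limit $\ft$ of $\ft_r$ is equivariant, and hence graded. It also follows that $\log\Pi_r-\log\Pi_{r+1}$ converges to the logarithm of the Jacobian of $\Ad m$ on $\fu/\ft$. These differences are uniformly integrable. Summing over $r$ gives
\begin{equation}\label{vol}
\E J(\ft)=J/C_0 .
\end{equation}
The operator $\Ad v^{-1}-1$ is non-zero and raises weights. So $\|R_t\|\ge e^{ct}$, while $|\det R_t|=e^{o(t)}$. Hence $R_r$ has both large and small singular values when $|r-t|\le c't$. Therefore
\begin{equation}\label{middle}
0<J(\ft)<J\quad\text{with positive probability.}
\end{equation}

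\emph{Step 2: counting information.} Put $B=(V,a'_{[0,t)})$. By Lemma \ref{neutral} and conditional independence,
\[
I(a_{[0,C_0t)};B\,|\,w)\le I(\cB_V;a'_{[0,t)}\,|\,\cW)=t\theta .
\]
Let $\kappa_r$ be the law of $(a_j)_{j\ge r}$ given $\cB^{(r)}=(w,B,a_{[0,r)})$, and include this process in the limit. There $\kappa_0$ is the law of the future given $\cB=(w,(\kappa_j)_{j\le0})$. Also $\kappa_1$ is obtained from $\kappa_0$ by conditioning on $a_0$ and shifting. So $\cB$ is an observation, and by the chain rule
\begin{equation}\label{info}
\theta(\cB)\le\theta/C_0 .
\end{equation}
Let $V'=\exp\fv'$ be the hull of its ergodic component.

\emph{Step 3: $\fv'\subset\ft$.} For $u$ in the coset $\Xi_rU_r$, let $\Phi_r(u)$ be the coordinate of $M'_tM_r^{-1}u\,m_r(m'_t)^{-1}$ modulo $V'_t$, where $V'_t$ here means $V(\sigma^t\omega')$. This is a $\cB^{(r)}$-measurable polynomial map of bounded degree. The point $\Phi_r(\Xi_r)$ is the coordinate of the coset of $\Xi'_t$, so it is tight.

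Identify tangent vectors with elements of $\fu_r$ by left translation. The derivative of $\Phi_r$ at $\Xi_r$ is $R_r$, followed by a linear map which is tight together with its inverse. Hence
\[
s_r=\inf_{e\in\fu_r\setminus\ft_r}\frac{|D_{\Xi_r}\Phi_r(e)|}{\dist(e,\ft_r)}\longrightarrow\infty .
\]
Include in the limit the conditional law $\varkappa_r$ of $(\Xi_r,\ft_r,|\Phi_r(\Xi_r)|,s_r)$ given $\cB^{(r)}$, where the last coordinate lies in $[0,\infty]$. The first marginal of the limit $\varkappa$ is the law of $\Xi$ given $\cB$. So it is non-concentrated on $\Xi V'$.

Suppose that $\fv'\not\subset\ft$ with positive probability. Then there is a sequence of sample values $\varkappa_r\to\varkappa$, together with $e\in\fv'$ and $\varepsilon,K>0$, such that the open set
\[
\{\dist(e,\ft)>2\varepsilon,\ |\Xi|<K,\ |\Phi|<K\}
\]
has positive $\varkappa$-measure. Let $\nu$ be the first marginal of the restriction of $\varkappa$ to this set. Choose $L_t\to\infty$ slowly. Let $D_t$ be the set of $u\in\Xi_rU_r$ such that $|\Phi_r(u)|\le K$ and
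\[
|D_u\Phi_r(e')|\ge L_t\quad\text{for all }e'\in\fu_r\text{ with }|e'-e|\le\varepsilon .
\]
Then $\dist(u,D_t)\to0$ for $\nu$-almost every $u$. Compose $\Phi_r$ with the curves given by Lemma \ref{curves}. The resulting curves are bounded and of bounded complexity, so they have bounded length. But their speed is at least $L_t$ on a fixed interval. This contradiction proves $\fv'\subset\ft$.

\emph{Step 4.} We now have $J(V')\ge J(\ft)$. Note that $\min\{\theta,y\}\ge\theta y/J$ for $0\le y\le J$, with strict inequality for $0<y<J$. So \eqref{min}, \eqref{vol}, \eqref{middle} and \eqref{info} give
\[
\theta/C_0\ge\E\min\{\theta,J(\ft)\}>\frac\theta J\,\E J(\ft)=\theta/C_0 ,
\]
a contradiction.
\end{proof}

\subsection{Growth of entropy in the quotient}
The isomorphism class of the graded Lie algebra $\fu/\fv$ is invariant. It is constant almost everywhere, because the orbits of an algebraic group action are countably separated \cite{Zi}. Choose $\cW$-measurably an isomorphism of $\fu/\fv$ with a fixed graded algebra $\fg$, and a base point in $\Xi U/V$.

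The coset $\Xi V$ then becomes a point $Z$ of $G=\exp\fg$, whose law given $\cW$ is non-concentrated. We keep the letters $M_r,m_r$ for the induced maps, so that
\[
Z_r=M_rZ,\qquad M_r(z)=M_r(1)\,m_r(z).
\]
These maps are determined by $(\cW,a_{[0,r)})$. They are \emph{affine}, meaning that each is a graded automorphism followed by a left translation. The \emph{size} of an affine map is the largest of the norms of the logarithm of its translation part, of its linear part, and of the inverse of its linear part.

We use a fixed graded norm on $\fg$, and also the quotient norms $|\cdot|_\omega$ coming from $\Gamma$. For the latter, the bracket is uniformly bounded and $\log\|m^{\pm1}\|$ is integrable. The map $\delta_{-r}m_r$ has size $e^{o(r)}$. For the quotient norms this also holds in $L^1$ after taking logarithms.

For a graded norm $q$ with bounded bracket, let $\mathcal D(q)$ be the Voronoi partition of a maximal $1$-separated set for the left invariant metric on $G$. A set $z\exp\{q\le R\}$, with $R\ge2$, meets at most $R^C$ cells. Let $[z]_t$ be the cell of $\delta_tz$ for the fixed norm. We replace it by a dummy symbol if $|\log z|>e^t$, so that it takes at most $e^{Ct}$ values. Since $Z_t$ is tight,
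\begin{equation}\label{rate}
[Z]_t\prec(\cW,a_{[0,t)}),\qquad H([Z]_t\,|\,\cW)=\theta t+o(t).
\end{equation}
Here the upper bound on the entropy follows from $I(a_{[0,t)};Z\,|\,\cW)=\theta t$, and the lower bound from Lemma \ref{track}.

A \emph{noise} is a sequence of couplings $(\omega,Y,\cG)$, indexed by some integers $T\to\infty$, with the following properties. The map $Y$ is a random affine map of size $e^{o(T)}$, $\cG$ is a $\sigma$-algebra containing $\cW$, and $(Y,\cG)$ is independent of the future given $\cW$. The noise is \emph{absorbed} if, for some $c>0$,
\begin{equation}\label{absorbed}
H([YZ]_T\,|\,\cG)\le\theta T+o(T),\qquad H([YZ]_T\,|\,\cG,Z)\ge cT .
\end{equation}
By \eqref{rate}, the first condition says that $I(Y;[YZ]_T\,|\,\cG)=o(T)$. Let $\fz$ be the center of $\fg$.

\begin{lemma}\label{central}
If there is an absorbed noise, then there is one with $Yz=z\exp\eta$ and $\eta\in\fz$.
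\end{lemma}
\begin{proof}[Proof of the lemma]
For an affine map $\Psi$, the function $P_\Psi(z)=\log(z^{-1}\Psi z)$ is a polynomial of bounded degree. Let $Z^1,\dots,Z^q$ be independent samples of $Z$ given $\cW$, and adjoin them to $\cG$. By non-concentration we can fix $q$ so that polynomials of this degree are almost surely determined by their values at these points. Put
\[
e(t)=H([YZ^1]_t,\dots,[YZ^q]_t\,|\,\cG).
\]
Then $e(T)\ge cT$ and $e(t)\le Ct$. Fix $0<\alpha<\chi_{\min}/\chi_{\max}$ and consider the levels $T(1+\alpha)^{-j}$. Two consecutive levels $t$ and $t'=(1+\alpha)t$, both comparable to $T$, satisfy $e(t')-e(t)\ge c'T$.

Adjoin to $\cG$ the cells $[YZ^j]_t$, and then a conditionally independent copy $Y_0$ of $Y$. Put $\Psi=Y_0^{-1}Y$. We still have $I(Y;[YZ]_{t'}|\cG)=o(T)$, and hence
\begin{equation}\label{c1}
H([\Psi Z]_{t'}\,|\,\cG)\le\theta t'+o(T).
\end{equation}
By interpolation, the cells at level $t'$ of the $\Psi$-images of $q$ fresh samples determine the cells $[YZ^j]_{t'}$ up to $e^{o(T)}$ choices. Therefore
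\begin{equation}\label{c2}
H([\Psi Z]_{t'}\,|\,\cG,Z)\ge c'T/q-o(T).
\end{equation}
Also by interpolation, all coefficients of the polynomial $P=\delta_tP_\Psi$ are at most $e^{o(T)}$.

Let $O$ be the linear part of $\Psi$, let $\xi\in\fg$ be a unit vector of weight $\chi$, and let $|\log z|\le e^{o(T)}$. Differentiate $z^{-1}\Psi z$ along $z\exp(s\xi)$ and apply $\delta_t$. This gives
\[
\bigl|O\xi-\Ad(\exp(-P(z)))\xi\bigr|\le e^{-\chi t+o(T)} .
\]
The map $O$ preserves weights, while $\Ad(\exp(-P(z)))-1$ raises them. So the latter operator has norm at most $e^{-\chi_{\min}t+o(T)}$. Hence $P(z)$ lies within a distance of the same order from $\fz$.

The point $\bar z=M_t^{-1}(1)$ is within $e^{-\chi_{\min}t+o(T)}$ of $Z$. Let $\eta$ be the orthogonal projection of $P_\Psi(\bar z)$ to $\fz$. By the choice of $\alpha$, we get $\delta_{t'}(P_\Psi(Z)-\eta)\to0$. Thus
\[
[\Psi Z]_{t'}\asymp[Z\exp\eta]_{t'} .
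\]
Both $[\Psi Z]_{t'}$ and $(\cW,a_{[0,t)})$ determine $[Z]_t$ up to $e^{o(T)}$ choices. So conditioning on $a_{[0,t)}$ lowers the entropy in \eqref{c1} by at least $\theta t-o(T)$. It does not change the entropy in \eqref{c2}. Now apply $M_t$. The triple consisting of $\sigma^t\omega$, the translation by $\exp(m_t\eta)$, and $(\cG,a_{[0,t)})$ is an absorbed noise with index $t'-t$.
\end{proof}

\begin{proposition}\label{growth}
There is no absorbed noise.
\end{proposition}
\begin{proof}
By Lemma \ref{central}, it suffices to consider a central noise $\eta$. Changing it on an event of small probability, we may assume that $|\eta|\le e^{o(T)}$ everywhere.

\emph{Step 1: repeated convolution.} Let $\eta^1,\eta^2,\dots$ be independent copies of $\eta$ given $\cG$, independent of the future. Put $\bar\eta^j=\eta^1+\dots+\eta^j$. Up to errors $o(T)$, and given $\cG$,
\begin{align*}
H([Z\exp\bar\eta^{j+1}]_T)-H([Z\exp\bar\eta^{j}]_T)&=I(\eta^{j+1};[Z\exp\bar\eta^{j+1}]_T)\\
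&\le I(\eta^{j+1};[Z\exp\eta^{j+1}]_T)=o(T).
\end{align*}
The inequality holds because $\bar\eta^j$ is independent of $(Z,\eta^{j+1})$. So if $K=K(T)\to\infty$ slowly enough, then $\bar\eta=\bar\eta^K$ and $B=[Z\exp\bar\eta]_T$ satisfy
\begin{equation}\label{KV}
H(B|\cG)\le\theta T+o(T).
\end{equation}

\emph{Step 2: a Gaussian limit.} For each $s$ take a randomly translated cubic grid of mesh $K^{-1/2}$ in $(\fz,|\cdot|_{\sigma^s\omega})$, and adjoin the translations to $\cG$. Let $\cG^{(r)}$ be generated by $\cG$, by $a_{[0,r)}$, and by the cells of $m_s\eta^j$ for $s\le r$ and $j\le K$. Put
\[
\nu_r=m_r\bigl(\bar\eta-\E[\bar\eta\,|\,\cG^{(r)}]\bigr),\qquad\Sigma_r=\mathrm{Cov}(\nu_r\,|\,\cG,a_{[0,r)}).
\]
Given $\cG^{(r)}$, the vector $\nu_r$ is a sum of $K$ independent centered terms of norm $O(K^{-1/2})$. Their conditional covariances are independent and identically distributed given $(\cG,a_{[0,r)})$. So $\Sigma_r$ is bounded. By the law of large numbers and the central limit theorem, the law of $\nu_r$ given $\cG^{(r)}$ is asymptotically the centered Gaussian with covariance $\Sigma_r$. Further conditioning decreases the mean covariance, so
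\[
\Sigma_{r+1}\le m(\sigma^r\omega)\,\Sigma_r\,m(\sigma^r\omega)^* .
\]

Let $r$ be uniform in $[0,T)$ and pass to a stationary limit. The range $\fy\subset\fz$ of $\Sigma$ satisfies $\fy\circ\sigma\subset m\fy$, and equality holds by stationarity. Hence $\fy$ is graded. Let $J_\fy$ be the sum of its weights, counted with multiplicity.

We claim that $\fy\ne0$ with positive probability. Otherwise $\Sigma_r\to0$. Since the grids are randomly translated, the next cell of $\eta^1$ is then, with probability tending to one, the cell of its conditional mean. It has at most $C(1+\|m\|)^C$ possible values. So all the cells of $\eta^1$ up to time $T$ together have entropy $o(T)$, given $\cG$ and the digits. This contradicts the second condition in \eqref{absorbed}.

\emph{Step 3: a lower bound for $H(B|\cG)$.} Fix $\ell$ and write $\mathbf a=a_{[r,r+\ell)}$. Apply the chain rule over blocks of length $\ell$, and average over the position of the first block. With $r$ uniform, \eqref{KV} gives
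\begin{equation}\label{blocks}
\ell\theta+o(1)\ge I(\mathbf a;B\,|\,\cG^{(r)})+I(\cG^{(r+\ell)};B\,|\,\cG^{(r)},\mathbf a).
\end{equation}

The point $Z_r\exp\nu_r$ is read from $(\cG^{(r)},B)$ with accuracy $o(1)$. In the limit $\nu\in\fy$. So by (C1), the first term is asymptotically at least $\ell$ times the information of the observation $(\cW,\fy,Z\exp\fy)$. The hull of an ergodic component of this observation lies in the preimage of $\exp\fy$ in $U$. By \eqref{min}, the first term is at least
\[
\ell\,\E\min\{\theta,J-J_\fy\}-o(1).
\]

For the second term, let $\beta$ be the cell of $m_\ell(\sigma^r\omega)\nu_r$ in a unit grid, truncated at radius $e^{C\ell}$. Given $(\cG^{(r)},\mathbf a)$, this vector is determined by $\cG^{(r+\ell)}$ up to the error $\nu_{r+\ell}$. It is determined by $B$ up to the error $\log Z_{r+\ell}+o(1)$. Both errors are tight, uniformly in $\ell$. By (C2), the second term is at least $H(\beta\,|\,\cG^{(r)},\mathbf a)-o(\ell)$.

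In the limit, the conditional law of the vector is the image under $m_\ell$ of a non-degenerate Gaussian on $\fy$. The Jacobian of $m_\ell$ on $\fy$ is $e^{\ell J_\fy+o(\ell)}$. So the second term is at least $\ell\,\E J_\fy-o(\ell)$.

Letting $T\to\infty$ and then $\ell\to\infty$ in \eqref{blocks}, we obtain $\theta\ge\E\min\{\theta+J_\fy,J\}$. This is impossible, since $J>\theta$ and $J_\fy>0$ with positive probability.
\end{proof}

\subsection{Overlaps}
The next result says that, once the later digits are known, the first $n$ digits influence $Z$ only through its cell at level $n$. This holds at every exponential scale.

\begin{proposition}\label{overlap}
For every integer $C_1>1$,
\[
H\bigl([Z]_{C_1n}\,\big|\,\cW,[Z]_n,a_{[n,C_1n)}\bigr)=o(n).
\]
\end{proposition}
\begin{proof}
Suppose that this entropy is at least $cn$ for infinitely many $n$. We construct an absorbed noise. Fix a large $T$ and put $r_i=n+iT$ for $0\le i\le i_*=[(C_1-1)n/T]$. In this proof, $o(T)$ refers to letting first $n\to\infty$ and then $T\to\infty$.

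Fix a maximal separated net in the symmetric space of graded Euclidean norms on $\fg$. Let $q_i$ be the point of the net nearest to the pullback of $|\cdot|_{\sigma^{r_i}\omega}$ by $m_{r_i}$. Let $\cC_i$ be the pair consisting of $q_i$ and the cell of $Z$ in $\mathcal D(q_i)$. The cell is replaced by a dummy symbol if $|\log Z|_\omega>e^n$.

The distance from $q_{i+1}$ to $q_i\circ\delta_T$ is $o(T)$ in $L^1$, and balls in the symmetric space have exponential volume growth. This has three consequences.
\begin{itemize}
\item $H(\cC_i|\cC_{i+1})=o(T)$.
\item Given $\cC_i$, the pair $\cC_{i+1}$ has $e^{CT}$ possible values, with $C$ uniformly integrable. So (C2) applies to it.
\item By the same estimate over longer times, $\cC_0\asymp[Z]_n$ and $\cC_{i_*}\asymp[Z]_{C_1n}$ given $\cW$, with errors $o(n)$.
\end{itemize}
Let $i$ be uniform in $[0,i_*)$, and condition on it throughout. We have
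\[
H(\cC_{i+1}|\cW,\cC_i)=H(\cC_{i+1}|\cW)-H(\cC_i|\cW)+H(\cC_i|\cW,\cC_{i+1}).
\]
Summing over $i$ and using \eqref{rate} gives
\begin{equation}\label{o1}
H(\cC_{i+1}\,|\,\cW,\cC_i)\le\theta T+o(T).
\end{equation}

Choose a finite $\cW$-measurable partition $\cP$ such that the laws of $[Z]_T$ given $\cW$ and given $\cP$ are $1/T$-close in mean total variation. By Lemma \ref{neutral}(2), the whole sequence $(\cP_{r_i},[Z_{r_i}]_T)_i$ has entropy $o(n)$ given $a_{[n,C_1n)}$. Write $r=r_i$. Our assumption and the chain rule give
\begin{equation}\label{o2}
H(\cC_{i+1}\,|\,\cW,\cC_i,\cP_r,[Z_r]_T)\ge cT/C_1-o(T).
\end{equation}

Let $\cC'$ be the pair consisting of $q_i$ and the cell of $M_r^{-1}(1)$ in $\mathcal D(q_i)$. Choose an affine map $R$, depending only on $\cC'$, as follows. The point $R(1)$ lies in this cell. The linear part of $R$ carries the fixed norm as close to $q_i$ as an automorphism can, up to a bounded factor. Then $Y=R^{-1}M_r^{-1}$ has tight size, and $YZ_r=R^{-1}Z$. Put $\cG=(i,\cW,\cC',\cP_r)$.

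Since $Z_r$ is tight, $\cC_i$ and $\cC'$ determine each other up to a tight number of choices. Also $\cC_{i+1}$ and $(\cC',[YZ_r]_T)$ determine each other up to $e^{o(T)}$ choices. So \eqref{o1} and \eqref{o2} become
\[
H([YZ_r]_T\,|\,\cG)\le\theta T+o(T),\qquad H([YZ_r]_T\,|\,\cG,[Z_r]_T)\ge cT/C_1-o(T).
\]
Up to $o(T)$, these entropies depend only on the law of $(Y,[Z_r]_T)$ given $\cG$.

The pair $(Y,\cG)$ is determined by $(i,\cW,a_{[0,r)})$. Replace $\sigma^r\omega$ by a point $\tilde\omega$ drawn independently from the same atom of $\cP$, and adjoin $\cW(\tilde\omega)$ to $\cG$. By the choice of $\cP$, this changes the conditional law of $(Y,[Z_r]_T)$ by $O(1/T)$ in mean total variation. So both entropies change by $o(T)$.

Now $Y$ and $Z(\tilde\omega)$ are independent given $\cG$. Hence conditioning on $Z(\tilde\omega)$ instead of its cell changes the second entropy by $o(T)$. Taking $n=n(T)$ large enough, we obtain an absorbed noise. This contradicts Proposition \ref{growth}.
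\end{proof}

\section{Overlaps and approximate periods}\label{periods}

We now prove Theorem \ref{tech}, treating its two statements together.
\begin{itemize}
\item \emph{Case I}, for statement (1). We take $V=U$, $\theta=0$, and $G$ trivial.
\item \emph{Case II}, for statement (2). We assume that it fails, and take the factor $V$ of Section \ref{minimal}.
\end{itemize}
In both cases $\theta<h$, and \eqref{rate} and Proposition \ref{overlap} hold. Put $X=(x,V^+)$. Then $\omega$ is determined by $(w,X)$, and $X_{-1}$ generates the same $\sigma$-algebra as $(X,a_{-1})$.

\subsection{Analytic equations of a coset}
We define a Euclidean space $\mathbf E$ with unit sphere $\mathbb S$, a vector $\xi(x)\in\mathbb S$, and a finite dimensional space $Q(\omega)$ of sections. A \emph{section} is an analytic function on $\R^d\times\mathbf E$ which is linear in the second variable. Its norm $\|\phi\|$ is its supremum on $\mathbb B\times\mathbb S$.

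In Case I let $\mathbf E=\R$ and $\xi=1$. Let $Q$ be the space of $\phi\in F(w)$ that vanish almost everywhere for the law of $x$ given $w$. By \eqref{Xi} and Lemma \ref{hull}, $Q=\Xi\fq$, where $\fq=\{\phi\in\Gamma:\ e_0(u\phi)=0\text{ for all }u\in U\}$.

In Case II put $n_\lambda=\dim F_\lambda$ and
\[
\mathbf E=\Bigl(\bigotimes_\lambda\textstyle\bigwedge^{n_\lambda}\mathcal J^*\Bigr)^{\otimes q},\qquad
\mathbf E_\Gamma=\Bigl(\displaystyle\bigotimes_\lambda\textstyle\bigwedge^{n_\lambda}\Gamma^*\Bigr)^{\otimes q}.
\]
Let $\xi(x)$ be the unit Pl\"ucker vector of the annihilators of the spaces $S_\lambda(x)$; its sign will not matter. Let $\xi_0\in\mathbf E_\Gamma$ be the corresponding vector for the spaces $\bigoplus_{\lambda'>\lambda}\Gamma_{\lambda'}$. Taking jets at $y$ induces a map $j_y^*:\mathbf E\to\mathbf E_\Gamma$, and $j_x^*\xi(x)$ is a non-zero multiple of $\Xi\xi_0$.

Every polynomial of degree at most $q$ in the entries of $u^{-1}$, $u\in\mathbf U$, is a linear function of $u\xi_0$. Fix $q$ so large that such polynomials define $V$. Let $\fq$ be the space of linear forms vanishing on $V\xi_0$. Let $Q$ consist of the sections $(y,e)\mapsto l(j_y^*e)$ with $l\in\Xi\fq$. Then, for another typical future $x'$ of the same past,
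\begin{equation}\label{coset}
Q\text{ vanishes at }(x',\xi(x'))\iff\Xi(w,x')\in\Xi V .
\end{equation}

The maps $g_a$ lift to maps $\hat g_a$ of $\R^d\times\mathbf E$, through the dual action on jets in Case II and trivially in Case I. After normalization they act on $\R^d\times\mathbb S$ as uniformly bi-Lipschitz maps. Integer translations act on the first coordinate only, and \eqref{vector} holds for the lifts. In both cases:
\begin{itemize}
\item $Q\circ\sigma$ is the pullback of $Q$ by $\hat g_{a_0}$, and $Q$ vanishes at $(x,\xi(x))$;
\item $\Xi\fq$ is a semialgebraic function of $(V,\Xi V)$;
\item $Q$ is the image of $\Xi\fq$ under a linear map which is a Lipschitz function of the basis of $F(w)$.
\end{itemize}

\subsection{Two pasts for the same future}

\begin{proposition}\label{coupling}
There is $c_0>0$ with the following property. For every integer $L>1$ and all large $n$, there is a symmetric coupling $(\omega,\omega')$ such that:
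\begin{enumerate}
\item $X=X'$, and the digits agree on $[-Ln,-n)$;
\item $a_{[-n,0)}\ne a'_{[-n,0)}$ with probability at least $c_0$;
\item with probability at least $1-1/L$, every $\phi\in Q(\sigma^{-Ln}\omega)$ is within $e^{-L^2n}\|\phi\|$ of an element of $Q(\sigma^{-Ln}\omega')$.
\end{enumerate}
\end{proposition}
\begin{proof}
We shift time by $n$, so that the word which varies is $\mathbf a=a_{[0,n)}$. Put $n'=(L-1)n$. Choose constants $L^2\ll C_1\ll C_2\ll C_3\ll C_4$, and put $r=C_3n$ and $T=C_4n$. Let $\cK$ be the cell of $(\Xi\fq)_{-n'}$ in a grid of mesh $e^{-C_1n}$. Let $\cV$ be the cell of $V^+_n$ in a grid of mesh $e^{-C_2n}$.

Take $\omega^0=\omega$ and further copies $\omega^1,\dots,\omega^p$, $p=\dim\fu$, conditionally independent given $(\cW,a_{[0,r)})$. Put
\[
\cE=\bigl(\cW,\ a_{[n,r)},\ (a^j_{[r,T)})_{j\le p},\ ([Z^j]_T)_{j\le p}\bigr).
\]
By Lemma \ref{neutral}(1), the digits in $\cE$ carry information $o(n)$ about $\mathbf a$, given $\cW$. By \eqref{rate}, all the cells $[Z^j]_n$ together have entropy $\theta n+o(n)$ given $\cW$. By Proposition \ref{overlap}, these cells and the digits determine the $[Z^j]_T$ up to entropy $o(n)$. Hence
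\begin{equation}\label{k1}
H(\mathbf a\,|\,\cE)\ge(h-\theta)n-o(n).
\end{equation}

We claim that $(\cK,\cV)\prec\cE$. For $\cK$ this holds because $(\Xi\fq)_{-n'}$ is computed from $\cW$ and $Z$ with a loss of accuracy $e^{O(n')}$.

For $\cV$, consider the vectors $\Delta^j=\log((\Xi^0_r)^{-1}\Xi^j_r)$, $1\le j\le p$. By non-concentration they form a basis of $\fu_r$. By Lemma \ref{read} they are read from $\cE$ with accuracy $e^{-c(r-n)}$. Let $\psi:\fu_r\to\fg$ be $\Ad(m_r)^{-1}$ followed by the projection. Its kernel is $\fv_r$, and its non-zero singular values are $e^{O(r)}$. The vectors $\psi\Delta^j=\log((Z^0)^{-1}Z^j)$ are read with accuracy $e^{-cT}$.

So $\fv_r$, and with it $V_r^+$, is read with accuracy $e^{-c(r-n)}$. The product of the matrices $m^+$ from time $n$ to time $r$ is read with accuracy $e^{-c(T-r)+O(r)}$. It acts on each weight space with condition number $e^{o(r)}$. This gives $V_n^+$ with the required accuracy, and proves the claim.

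By \eqref{k1} and the claim,
\[
H(\mathbf a\,|\,a_{[-r,0)},a_{[n,T)},\cV,\cK)\ge(h-\theta)n-o(n).
\]
By Lemma \ref{read}, we can also transport $V_n^+$ back to time $-n'$, with a loss of accuracy $e^{O(Ln)}$. This gives $\cK\prec(a_{[-r,T)},\cV)$. Now $(a_{[n,T)},\cV)$ is a function of $X_n$. So further conditioning on $X_n$ lowers the last entropy by at most $I(a_{[-r,n)};X_n)+o(n)$. This is $o(n)$ by Lemma \ref{neutral}(1). Therefore
\[
H(\mathbf a\,|\,X_n,a_{[-r,0)},\cK)\ge(h-\theta)n-o(n).
\]
Let $\omega'$ be a conditionally independent copy of $\omega$ given $(X_n,a_{[-r,0)},\cK)$. Then (1) is clear. Fano's inequality gives (2) with $c_0=(h-\theta)/(2\log|\mathcal A|)$. For (3), note that the two points have the same $\cK$, and that their bases of $F$ at time $-n'$ are read from the same digits.
\end{proof}

\subsection{An analytic set that depends only on the future}
Let $\mathcal O$ be the ring of analytic germs at $x$, with maximal ideal $\mathfrak m$. Let $\cI(X)$ be the smallest $\mathcal O$-module of germs of sections which contains $Q(w,X)$ for almost every $w$ given $X$. It exists because $\mathcal O$ is Noetherian. Choose measurably in $X$ a minimal system of generators $\Phi=(\phi_1,\dots,\phi_s)$ from the spaces $Q(w,X)$. Let $\cS(X)\subset\R^d\times\mathbb S$ be the common zero set of all global sections whose germs lie in $\cI(X)$.

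\begin{lemma}\label{spine}
Almost surely:
\begin{enumerate}
\item $\hat g_{a_0}\cS(X_1)=\cS(X)$, the point $(x,\xi(x))$ lies in $\cS(X)$, and $Q$ vanishes on $\cS(X)$;
\item there is $K=K(X)$ such that $K|\Phi(p)|\ge\dist(p,\cS(X))^K$ for all $p=(y,e)$ with $|y-x|\le1/K$.
\end{enumerate}
\end{lemma}
\begin{proof}[Proof of the lemma]
The pullback of $\cI(X)$ by $\hat g_{a_0}$ is contained in $\cI(X_1)$. So the codimension of $\cI$ modulo $\mathfrak m^j$ does not increase along orbits. By stationarity it is constant, for every $j$. By Krull's intersection theorem the inclusion is an equality. Since $\hat g_{a_0}$ is a global analytic diffeomorphism, the first assertion of (1) follows. The other two follow from the definitions.

For (2), stratify the zero set of $\Phi$ near $\{x\}\times\mathbb S$ into finitely many connected analytic manifolds. Over a small enough ball around $x$, every stratum that is present accumulates on $\{x\}\times\mathbb S$. A global section with germ in $\cI(X)$ vanishes on a non-empty open subset of such a stratum, and hence on all of it. So over this ball $\cS(X)$ is the zero set of $\Phi$. Now apply the \L ojasiewicz inequality.
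\end{proof}

Call $k\in\Z^d$ an \emph{$N$-period} of $X$ if
\[
\dist(p\pm k,\cS(X))\le e^{-N}\quad\text{for all }p=(y,e)\in\cS(X)\text{ with }|y|\le e^N .
\]

\begin{lemma}\label{one}
For every $\varepsilon>0$, with probability at least $c_0-o(1)$ as $N\to\infty$, the point $X$ has a non-zero $N$-period of length at most $e^{\varepsilon N}$.
\end{lemma}
\begin{proof}[Proof of the lemma]
Apply Proposition \ref{coupling} with $L=L(N)\to\infty$ slowly and $n=\lceil2N/L\rceil$. Let $k$ be the vector of $a'_{[-n,0)}$ minus the vector of $a_{[-n,0)}$. Then $|k|\le e^{o(N)}$ and $H(k)=o(N)$. Also $k\ne0$ with probability at least $c_0$.

Let $E$ be the event that $\dist(p+k,\cS(X))>e^{-N}$ for some $p=(y,e)\in\cS(X)$ with $|y|\le e^N$. By symmetry of the coupling, it suffices to prove that $\mathbb P(E)\to0$. On $E$, choose such a point $p$ as a function of $(X,k)$, and put
\[
p_r=\hat g_{a_r}\circ\dots\circ\hat g_{a_{-1}}(p+k),\qquad r<0 .
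\]
By \eqref{vector}, $p_{-Ln}$ is the image of $p$ under the branch given by the digits of $\omega'$. So $Q(\sigma^{-Ln}\omega')$ vanishes at $p_{-Ln}$.

Let $r$ be uniform in $[-4N,-3N]$. By Proposition \ref{coupling}(3) and equivariance,
\[
|\phi(p_r)|\le e^{-2LN+O(N)}\|\phi\|\qquad\text{for all }\phi\in Q_r .
\]
On the other hand, $\dist(p_r,\cS(X_r))\ge e^{-CN}$, and the first coordinate of $p_r$ is at distance $o(1)$ from $x_r$. By Lemma \ref{spine}(2), $|\Phi_r(p_r)|\ge e^{-K'N}$ with $K'$ tight.

Write $\phi=\sum_jc_j\phi_j$ near $x_r$. The vector $\mathbf c(\phi)=(c_j(x_r))_j\in\R^s$ is the class of $\phi$ in $\cI/\mathfrak m\cI$. Since $L\to\infty$, the two estimates show that the unit vector
\[
u_r=\Phi_r(p_r)/|\Phi_r(p_r)|
\]
is asymptotically orthogonal to $\mathbf c(Q_r)$ on $E$.

The pair $(u_r,1_E)$ is a function of $(X_r,k)$. By the chain rule, for fixed $j$,
\[
I(a_{[r-j,r)};k\,|\,X_r)\le jH(k)/N\to0
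\]
on average over $r$. So in the limit $(u,1_E)$ is independent of the past given $X$. If the limit event $E$ had positive probability, then on it $u$ would be orthogonal to $\mathbf c(Q(w,X))$ for almost every $w$. A proper submodule of $\cI(X)$ would then contain almost all the $Q(w,X)$. This contradicts the definition of $\cI(X)$.
\end{proof}

\subsection{The periods span a lattice}
This is the only place where irreducibility enters. For a rational subspace $\Delta$, let $\mathrm{ht}\,\Delta$ be the logarithm of the norm of its primitive Pl\"ucker vector.

\begin{lemma}\label{height}
If $0<\dim\Delta<d$, then $\mathrm{ht}\,\Delta+\mathrm{ht}\,A^j\Delta\ge cj-C$ for all $j\ge0$. The constants $c,C>0$ depend only on $A$.
\end{lemma}
\begin{proof}[Proof of the lemma]
The matrix $A$ is diagonalizable over a number field. Expand the Pl\"ucker vector of $\Delta$ in a fixed eigenbasis of the exterior power of $A$. No power of $A$ preserves $\Delta$. So two of the non-zero coordinates belong to eigenvalues whose ratio $\beta$ is not a root of unity. By Kronecker's theorem $\beta$ has positive Weil height \cite{BG}, and there are finitely many possible $\beta$.

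The ratio of these two coordinates has Weil height at most $\mathrm{ht}\,\Delta+C$. For $A^j\Delta$ the ratio is multiplied by $\beta^j$, and its height is at most $\mathrm{ht}\,A^j\Delta+C$. The height of $\beta^j$ is $j$ times that of $\beta$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lattice}
For every $\varepsilon\in(0,1)$ and all large $N$, with probability at least $c_0/2$ the point $X$ has $d$ linearly independent $N$-periods of length at most $e^{\varepsilon N}$.
\end{lemma}
\begin{proof}[Proof of the lemma]
By Lemma \ref{spine}(1), if $k$ is an $R$-period of $X_{-j}$, then $A^jk$ is an $(R-C'j)$-period of $X$. Here we take $C'\ge\log\|A\|$ to depend only on $f$.

Fix large constants $i_0$ and $D$, and put $N_i=\varepsilon D^{i-i_0}N$ for $1\le i\le i_0$. Let $\Delta^i(X)$ be the span of the $(2N-N_i)$-periods of length at most $e^{N_i}$. Its height is at most $dN_i$. With $j=[N_{i+1}/(2C')]$ we have
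\[
\Delta^i(X)\subset\Delta^{i+1}(X),\qquad A^j\Delta^i(X_{-j})\subset\Delta^{i+1}(X).
\]
For some $i$, the expected dimensions of $\Delta^i$ and $\Delta^{i+1}$ differ by at most $d/(i_0-1)$. By stationarity, both inclusions are then equalities with probability at least $1-2d/(i_0-1)$. In that case $A^j\Delta^i(X_{-j})=\Delta^i(X)$.

If $D$ is large, Lemma \ref{height} then forces $\Delta^i(X)$ to be $0$ or $\R^d$. By Lemma \ref{one}, $\Delta^1(X)\ne0$ with probability at least $c_0-o(1)$. It remains to take $i_0$ large.
\end{proof}

\subsection{Proof of Theorem \ref{tech}}
Let $\varepsilon\to0$ slowly in Lemma \ref{lattice}. With probability at least $c_0/2$, we obtain a lattice $\mathbb L=\mathbb L(X)\subset\Z^d$ generated by $d$ $N$-periods of length $e^{o(N)}$. Its index is $e^{o(N)}$.

Every $k\in\mathbb L$ with $|k|\le e^{N/2}$ is a sum of $e^{N/2+o(N)}$ generators and their negatives. Start from $(x,\xi(x))\in\cS(X)$. Add these terms one at a time, and after each step move to a nearest point of $\cS(X)$. Translations are isometries, so the errors add up, and
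\[
\dist\bigl((x+k,\xi(x)),\cS(X)\bigr)\le e^{-N/3}.
\]
Put $n=[c_1N]$, where $c_1>0$ is small. For $-n\le r<0$ and $\phi\in Q_r$ we conclude that
\begin{equation}\label{small}
\bigl|\phi\bigl(\hat g_{a_r}\circ\dots\circ\hat g_{a_{-1}}(x+k,\xi(x))\bigr)\bigr|=o(1)\|\phi\| ,
\end{equation}
uniformly over those $k$ for which the point lies in $\mathbb B\times\mathbb S$.

\emph{Case I.} Take $r=-n$. If $c_1$ is small, the preimage of $\mathbb B$ under the branch in \eqref{small} lies within $e^{N/2}/2$ of $x$. So the points in \eqref{small} are $e^{o(N)}4^{-n}$-dense in $\mathbb B$. This is impossible for $\phi\ne0$, because the Lipschitz constants of unit vectors of $Q_r$ are tight. Hence $Q=0$ with positive probability, and so almost surely. This proves statement (1).

\emph{Case II.} Let $B$ be the class modulo $\mathbb L$ of the vector of $a_{[-n,0)}$, and let $B$ be trivial when $\mathbb L$ is not defined. Then $H(B|X)=o(n)$. By Lemma \ref{neutral}(1),
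\begin{equation}\label{free}
H(a_{[-n,0)}\,|\,X,B)\ge nh-o(n).
\end{equation}
Let $r$ be uniform in $[-n,0)$. Let $\omega'$ be a conditionally independent copy of $\omega$ given $(X,B,a_{[-n,r)})$. When $\mathbb L$ is defined, the vectors of $a_{[r,0)}$ and $a'_{[r,0)}$ differ by an element of $\mathbb L$ of length at most $e^{N/2}$. So \eqref{small} says that $Q_r$ nearly vanishes at $(x'_r,\xi(x'_r))$.

Pass to the limit of $(\sigma^r\omega,\sigma^r\omega')$. The two limit points have the same past $w$. By \eqref{free} and the chain rule, for each fixed $\ell$ the entropy of $a_{[r,r+\ell)}$ given $(X,B,a_{[-n,r)})$ tends to $\ell h$. By Pinsker's inequality, this conditional law is asymptotically the law given the past. Hence in the limit $x'$ is independent of $(x,V)$ given $w$.

By \eqref{coset}, $\Xi(w,x')\in\Xi V$ with probability at least $c_0/2$. But the law of $\Xi(w,x')$ given $w$ is non-concentrated on $\Xi U$, and $V\ne U$ because $J>0$. This contradiction proves statement (2).\qed

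\section{Proofs of Main Results}\label{proofs}

\subsection{Proof of Theorem \ref{measures}}
If $h=0$, the result follows from Proposition \ref{LY}. Let $h>0$, fix $i$, and put $J_i=\sum_{j\le i}d_j\lambda_j$. Let $\mathrm{ev}_y\in F_{\lambda_i}^*$ be evaluation at $y$, and consider the observation $\cB=(w,\mathrm{ev}_x)$. Denote its hull by $V$.

We first bound $\theta(\cB)$ from above. By \eqref{fast}, the functions in $F_{\lambda_i}$ are constant on the $i$-th fast leaves. By the choice of $\mathbb I$ and the Borel--Cantelli lemma, the points with the same past as $\omega$ fill a neighborhood of $x$ in its unstable leaf. So if we join $w$ with a partition subordinate to the fast leaves, we get a subordinate partition that refines $\cB$.

Cylinders of length $n+C$ lie in small Bowen balls of length $n$. By Proposition \ref{LY} and Fatou's lemma,
\[
H(a_{[0,n)}|\cB)\ge n\sum_{j>i}\gamma_j\lambda_j-o(n).
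\]
Therefore
\begin{equation}\label{upper}
\theta(\cB)\le\sum_{j\le i}\gamma_j\lambda_j\le\min\{h,J_i\}.
\end{equation}

Next we show that $J(V)\ge J_i$. Consider the set of restrictions to $F_{\lambda_i}$ of the forms $e_0\circ(\Xi u)^{-1}$, $u\in U$. It depends only on $w$. It is an orbit of a unipotent group, so it is a smooth real algebraic set. By \eqref{Xi}, it contains $\mathrm{ev}_y$ for almost every $y$ with respect to the law of $x$ given $w$.

A polynomial vanishing on this orbit, evaluated at $\mathrm{ev}_y$, is a function of $y$ which belongs to some $F_\lambda$. By Theorem \ref{tech}(1), applied with $\lambda^*\ge\lambda$, this function vanishes identically. Hence the orbit contains $\mathrm{ev}_y$ for all $y\in\mathbb B$. So its tangent space at $\mathrm{ev}_x$ contains all the forms $\phi\mapsto d_x\phi(v)$, $v\in\R^d$.

Let $v\ne0$ lie in the Oseledets space of $Df$ with exponent $\lambda_j$, $j\le i$. The pairing $d_x\phi(v)$ is invariant under the dynamics. Comparing exponents, in both time directions, shows that this form vanishes on $E_>$ and on $E_\lambda$ for $\lambda\ne\lambda_j$. So it is non-zero on $E_{\lambda_j}$. It follows that the map
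\[
\fu\ni e\longmapsto e_0\circ e\,\big|_{\bigoplus_{\lambda\le\lambda_i}\Gamma_\lambda}
\]
has rank at least $d_j$ on $\fu_{\lambda_j}$. This map vanishes on $\fv$, because $\mathrm{ev}_x$ is $\cB$-measurable and is therefore constant along $\Xi V$. Hence $J(V)\ge J_i$.

Now Theorem \ref{tech}(2) and \eqref{upper} give
\[
\sum_{j\le i}\gamma_j\lambda_j=\min\{h,J_i\}\qquad\text{for every }i .
\]
Thus $\gamma_j=d_j$ for the smallest exponents until the entropy is used up, and $\gamma_j=0$ after that, with at most one intermediate value. This says that $\sum_j\gamma_j=\dim_L\mu$. Proposition \ref{LY} completes the proof.

\subsection{Proof of Theorem \ref{sets}}
By \eqref{smax}, $\Lambda$ carries an ergodic measure $\mu$ with $\dim_L\mu=s(\Lambda)$. Theorem \ref{measures} gives
\[
\dim_H\Lambda\ge\dim_H\mu=s(\Lambda).
\]

For the reverse inequality we use \cite[Theorem 1.1]{FS1}. It states that, for a $C^1$ iterated function system in $\R^d$, the upper box dimension of the image of any subshift is at most the zero of the sub-additive singular value pressure of that subshift.

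Take a Markov partition of $\T^d$ of small diameter and lift its elements to $\R^d$. Each allowed transition corresponds to a contraction $y\mapsto\tilde f^{-1}(y+a)$ with $a\in\Z^d$, so we obtain such a system on a large ball. The sequences of transitions that code points of $\Lambda$ form a subshift. The coding is boundedly finite-to-one, so this subshift has the same pressure as $\Lambda$. Hence $\overline{\dim}_B\Lambda\le s(\Lambda)$, and the theorem follows.

\section{Application: a comment on Cao, Pesin and Zhao's result}\label{application}

Let $\Lambda_f$ be a transitive repeller of $f$. Every map $g$ that is $C^1$ close to $f$ has a repeller $\Lambda_g$ conjugate to $\Lambda_f$. It is proved in \cite[Theorems 3.5 and 4.1]{CPZ} that $s(\Lambda_g)$ is continuous in the $C^1$ topology among $C^{1+\gamma}$ maps. It is also shown there that $s(\Lambda_g)$ is a dimension of Carath\'eodory type, called the Carath\'eodory singular dimension. In our setting these become statements about the Hausdorff dimension.

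\begin{theorem}\label{continuity}
Let $f$ be a totally irreducible real analytic expanding map of $\T^d$, and let $\Lambda_f$ be a transitive repeller. Then the Hausdorff, box and Carath\'eodory singular dimensions of $\Lambda_f$ coincide. Moreover, $\dim_H\Lambda_g\to\dim_H\Lambda_f$ as analytic maps $g$ tend to $f$ in the $C^1$ topology.
\end{theorem}
\begin{proof}
Maps that are $C^1$ close to $f$ are expanding and homotopic to $f$, so they are totally irreducible. Theorem \ref{sets} gives $\dim_H\Lambda_g=\dim_B\Lambda_g=s(\Lambda_g)$ for each analytic one. The cited results of \cite{CPZ} complete the proof.
\end{proof}

\end{document}
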